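\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Fact}[Thm]{Fact}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{question}[Thm]{Question}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\sca}[2]{\langle #1,#2\rangle}
\newcommand{\bq}{\begin{quotation}}
\newcommand{\eq}{\end{quotation}}

\begin{document}

\title{Non-tempered homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
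\maketitle

\begin{abstract}
\noindent
Let $G$ be a real semisimple Lie group and $H$ a closed subgroup with finitely many components. We compute exactly the best bound for the spherical coefficients of $L^2(G/H)$. When $G$ is complex or quasi-split, this bound is that of a flag variety $G/P$, and $P$ can be read off from the limit algebras of $\g h$. The case of a Borel subgroup is the temperedness theorem of Benoist and Kobayashi. The proof uses no classification, and it also settles two of their conjectures.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Let $G$ be a connected linear real semisimple Lie group and $H$ a closed subgroup with finitely many connected components. In \cite{BK1,BK2,BK3,BK4}, Benoist and Kobayashi determine when the representation $\pi_{G/H}$ of $G$ in $L^2(G/H)$ is tempered. The main theorem of \cite{BK4} deals with complex $G$ and $H$. It says that temperedness is equivalent to each of four conditions on $\g h$: an inequality between eigenvalues, a solvable limit algebra, a transversal maximal unipotent subalgebra, and a regular element in $\g h^\perp$. Its proof rests on the classification carried out in \cite{BK3}.

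We show that these equivalences are the first case of a theorem about all such homogeneous spaces, tempered or not.

\subsection{Real homogeneous spaces}
\bq
We first give an exact formula, valid for every $G$.
\eq

Fix an Iwasawa decomposition $G=KAN$, with closed Weyl chamber $\g a^+$ and Weyl group $W$. We identify $\g a$ with its dual by the Killing form, and denote by $\delta$ the half sum of the positive roots, counted with multiplicity. The spherical function of parameter $\mu\in\g a_\C$ is
\[
\ph_\mu(g):=\int_K e^{\sca{\mu-\delta}{\log a(gk)}}\,dk,\qquad\text{where } g\in K\,a(g)\,N .
\]
The function that we want to compute is
\[
\Xi_{G/H}(g):=\sup\{\,|\sca{\pi_{G/H}(g)v}{v'}| \;:\; v,v' \text{ are $K$-invariant unit vectors}\,\}.
\]
For $Y\in\g g$, let $Y^+\in\g a^+$ be the conjugate of the hyperbolic part of $Y$. If $Y$ acts on a space $V$, let $\rho_V(Y):=\frac12\sum|\re z|$, the sum being over the eigenvalues $z$ of $Y$. We set
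\[
\Phi_{\g h}:=\tfrac12(\rho_{\g h}-\rho_{\g g/\g h})=\tfrac12\rho_{\g g}-\rho_{\g g/\g h}\qquad\text{on }\g h .
\]
We will see that $\Phi_{\g h}(Y)-\frac12|Y^+|^2$ attains its maximum on $\g h$, and that $Y^+$ is the same at all maximum points. We call this vector $\la(\g h)$.

\begin{Thm}\label{thmreal}
Let $H\subset G$ be a closed subgroup with finitely many components and $\la:=\la(\g h)$. Then
\[
\Xi_{G/H}(g)=\ph_\la(g)\qquad\text{for all } g\in G .
\]
Moreover $\ph_\la$ is a locally uniform limit of diagonal coefficients of $\pi_{G/H}$, and for every finite positive measure $\nu$ on $G$ the norm $\|\pi_{G/H}(\nu)\|$ depends only on $\nu$ and $\la$.
\end{Thm}

The case $\la=0$ is the criterion $\rho_{\g h}\le\rho_{\g g/\g h}$ of \cite{BK1,BK2}. Beyond it, the closest result is due to Benoist and Liang \cite{BL}. They prove that, when $\pi_{G/H}$ is not tempered, its optimal integrability exponent $p$ satisfies $1-1/p=\sup\rho_{\g h}/\rho_{\g g}$. Theorem \ref{thmreal} replaces this number by the exact bound at each point of $G$. For discrete subgroups, Lutsko, Weich and Wolf \cite{LWW} relate the exponential rates of decay to Quint's growth indicator.

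\subsection{Complex homogeneous spaces}
\bq
For complex groups we identify $\la(\g h)$ geometrically.
\eq

Let $G$ be complex and let $\Pi$ be its set of simple roots. For $I\subset\Pi$, let $\g p_I=\g l_I\oplus\g u_I$ be the standard parabolic subalgebra whose Levi factor has simple roots $I$. Let $P_I$ be its group, $\g u_I^-$ the opposite nilradical, and $\delta_I\in\g a$ the half sum of the positive roots of $\g l_I$.

Let $\mathcal L$ be the variety of Lie subalgebras of $\g g$. A \emph{limit} of $\g h$ is a point of the closure of $\Ad G\,\g h$ in $\mathcal L$. There are always limits normalized by $\g n$. Let $H$ be the closure of the connected subgroup with Lie algebra $\g h$, and consider the following conditions.
\begin{itemize}\setlength{\itemindent}{1.5em}
\item[$Dec$:] $\Xi_{G/H}=\Xi_{G/P_I}$, and $\|\pi_{G/H}(\nu)\|=\|\pi_{G/P_I}(\nu)\|$ for every finite positive measure $\nu$ on $G$.
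\item[$Rho$:] $\la(\g h)=\delta_I^+$.
\item[$Lim$:] every limit $\g r$ of $\g h$ normalized by $\g n$ satisfies $[\g l_I,\g l_I]\subset\g r\subset\g p_I$.
\item[$Tra$:] a conjugate of $\g h$ meets $\g u_J^-$ trivially if and only if $J\supset I$.
\item[$Orb$:] the nilpotent elements of $\overline{\Ad G\,\g h^\perp}$ form the set $\Ad G\,\g u_I$, and the minimal dimension of the centralizer of an element of $\g h^\perp$ is $\dim\g l_I$.
\item[$Rep$:] $I$ is the smallest of the sets $I_\mu:=\{\alpha\in\Pi:\sca\alpha\mu=0\}$, where $\mu$ runs over the highest weights of the finite-dimensional irreducible $\g g$-modules containing an $\g h$-stable line.
\end{itemize}

\begin{Thm}\label{thmcom}
Let $\g g$ be a complex semisimple Lie algebra and $\g h$ a complex Lie subalgebra. There is a unique subset $I=I(\g h)$ of $\Pi$ for which all six conditions hold.
\end{Thm}

We call $I(\g h)$ the \emph{type} of $\g h$. Each of the six conditions detects whether it is empty. This gives \cite[Thm.~1.6]{BK4}, and a positive answer to \cite[Question 5.10]{BK4} on regular highest weights. As a non-tempered example, $SL(2n,\C)/Sp(2n,\C)$ has the same function $\Xi$ as the variety of flags $V_2\subset V_4\subset\dots\subset\C^{2n}$ with $\dim V_j=j$.

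The group $P_I$ is the parabolic subgroup that Knop attaches to a $G$-variety \cite{Kn1,Kn2}, and the agreement of $Tra$, $Orb$ and $Rep$ is essentially contained in his work. The main point of Theorem \ref{thmcom} is that this subgroup governs $Rho$ and $Dec$.

\begin{Cor}\label{corloc}
The map $\g h\mapsto I(\g h)$ is locally constant on $\mathcal L$.
\end{Cor}

For $I=\emptyset$ this is \cite[Cor.~1.7]{BK4}, whose proof there needs unitary representations. Ours does not.

\subsection{Quasi-split groups and the orbit philosophy}
\bq
The geometric description extends exactly to the quasi-split groups.
\eq

\begin{Thm}\label{thmqs}
Let $G$ be quasi-split, $H$ a closed subgroup with finitely many components, and $I:=I(\g h_\C)$. Then $\g p_I$ is defined over $\R$, one has $\la(\g h)=\delta_I^+$, and $Dec$ holds with $P_I:=N_G(\g p_I)$. In particular,
\[
\pi_{G/H}\text{ is tempered}\iff\g h^\perp\text{ has a regular element}\iff\g h\text{ has a solvable limit}.
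\]
\end{Thm}

\begin{Rem}
If $G$ is not quasi-split, the first equivalence fails for $H=K$. In general, neither $\g h_\C$ nor a limit of $\g h$ determines $\la(\g h)$. In $\g{so}(n,1)$, with $n\ge4$, the subalgebras $\g{so}(n)$ and $\g{so}(n-1,1)$ are conjugate over $\C$ and have the common limit $\g{so}(n-1)\ltimes\R^{n-1}$. Yet $\la$ vanishes only for the first one.
\end{Rem}

\begin{Cor}\label{corsph}
Keep the assumptions of Theorem \ref{thmqs}. If an irreducible spherical representation of parameter $\mu$ is weakly contained in $L^2(G/H)$, then $\re\mu\in W\delta_I^+$. When $G$ and $H$ are complex, this representation is a constituent of $\Ind_{P_I}^G\chi$ for a unitary character $\chi$.
\end{Cor}

Thus the whole spherical spectrum has a single Arthur $SL_2$-type. This is in line with what Clozel \cite{Cl} deduces from Arthur's conjectures for reductive $H$, and with the conjectures of Sakellaridis and Venkatesh \cite{SV} for spherical varieties.

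\subsection{Two conjectures}
\bq
Our two main tools each prove a conjecture of Benoist and Kobayashi.
\eq

\begin{Thm}\label{thmort}
Let $V$ be an orthogonal representation of a real or complex semisimple Lie algebra $\g h$. If its generic stabilizer is abelian, then $\rho_{\g h}\le\rho_V$.
\end{Thm}

This is \cite[Conj.~2.10 and 2.13]{BK3}. It is checked there, case by case, for simple $\g h$ and for $V=\g g/\g h$.

\begin{Thm}\label{thmind}
Let $P$ be a parabolic subgroup of $G$ with Levi factor $L$, and $\pi$ a unitary representation of $P$. Then $\Ind_P^G\pi$ is tempered if and only if $\pi|_L$ is tempered.
\end{Thm}

This is \cite[Conj.~5.11]{BK4}. According to \cite{BK4}, the ``only if'' part was known, as was the ``if'' part for $SL(n,\R)$ and $SL(n,\C)$, and for $\pi$ trivial on the unipotent radical.

\subsection{Strategy of proof and organization}

Chapter \ref{secalg} is algebraic. Its core is Proposition \ref{proort}, a sharp inequality for representations of compact groups. To prove it we slide $Y$ along a coroot until it fixes a vector, and then pass to the slice representation. This replaces the classification.

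Chapter \ref{secdec} proves Theorem \ref{thmreal}. The upper bound builds on the domination argument of \cite{BK2}. For the lower bound we estimate one coefficient along one ray, and the heat kernel turns this estimate into an equality on all of $G$. Chapter \ref{secapp} proves Corollary \ref{corsph} and Theorem \ref{thmind}, and states what remains open.

Statement numbers in \cite{BK3,BK4,HO} refer to the arXiv versions.

\section{The type of a subalgebra}\label{secalg}

This chapter proves all the assertions of the introduction that do not involve unitary representations.

\subsection{Notations}\label{secnot}

By an algebraic group we mean an open subgroup of the group of real points of a linear algebraic group. Let $H=SV$ be an algebraic subgroup of $G$, with $S$ reductive and $V$ the unipotent radical. After a conjugation, there is a parabolic subgroup $Q=MU\supset AN$ with Levi factor $M\supset A$ such that
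\[
S\subset M\quad\text{and}\quad V\subset U,
\]
see \cite[Lem.~4.8]{BK4}. By Mostow's theorem we may also assume that $S$ is stable under the Cartan involution and that $\g a_S:=\g a\cap\g s$ is a Cartan subspace of $\g s$. We fix a closed Weyl chamber $\g a_S^+$ of $\g s$ in $\g a_S$, and set $K_S:=K\cap S$ and $K_M:=K\cap M$.

By \cite[Lem.~4.7]{BK4}, $\g v$ has an $S$-stable complement $E$ in $\g u$ such that $\exp\colon E\to U/V$ is bijective. When $G$ and $H$ are complex, all these objects are taken complex. The $S$-module $\g g/\g h$ is $\g u^*\oplus\g m/\g s\oplus E$, hence
\begin{equation}\label{eqphi}
2\Phi_{\g h}=\rho_{\g s}-\rho_{\g m/\g s}-2\rho_E\qquad\text{on }\g a_S .
\end{equation}

A unipotent group acting algebraically on a real projective variety has a fixed point in each orbit closure: take successive limits along one-parameter subgroups adapted to a central series. So every subalgebra has a limit normalized by $\g n$.

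\subsection{The optimal vector}
\bq
We construct $\la(\g h)$, in the manner of Kempf's optimal one-parameter subgroup \cite{Ke}.
\eq

\begin{Lem}\label{lemopt}
Let $\g h$ be a subalgebra of $\g g$. There is a unique $\la=\la(\g h)\in\g a^+$ such that
\begin{equation}\label{eqopt}
\Phi_{\g h}(Y)\le\sca\la{Y^+}\qquad\text{for all }Y\in\g h,
\end{equation}
with equality at some $Y_0\in\g h$ satisfying $Y_0^+=\la$. One has $-\la\in W\la$ and $\la([\g h,\g h])=\la(\g h)$. When $H$ is algebraic, one can choose $Y_0\in\g a_S^+$ so that $\Phi_{\g h}\le\sca{Y_0}{\cdot}$ on $\g a_S^+$.
\end{Lem}

\begin{proof}
For such a $\la$ one has $\Phi_{\g h}(Y)-\frac12|Y^+|^2\le\frac12|\la|^2-\frac12|Y^+-\la|^2$, with equality at $Y_0$. So $\la$ is unique, and is the vector of the introduction.

Assume first that $H$ is algebraic. On $\g a_S^+$ the function $\rho_{\g s}$ is linear, so by \eqref{eqphi} $\Phi_{\g h}$ is concave and positively homogeneous there. Let $Y_0$ be the unique maximum point of $\Phi_{\g h}-\frac12|\cdot|^2$ on $\g a_S^+$. Varying along the ray of $Y_0$ gives $\Phi_{\g h}(Y_0)=|Y_0|^2$. For $Y\in\g a_S^+$ and $t>0$,
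\[
t\,\Phi_{\g h}(Y)\le\Phi_{\g h}(Y_0+tY)-\Phi_{\g h}(Y_0)\le\tfrac12|Y_0+tY|^2-\tfrac12|Y_0|^2 .
\]
Letting $t\to0$ gives $\Phi_{\g h}(Y)\le\sca{Y_0}Y\le\sca{Y_0^+}{Y^+}$. The hyperbolic part of any element of $\g h$ is $H$-conjugate into $\g a_S^+$, so \eqref{eqopt} holds with $\la=Y_0^+$. Since $\Phi_{\g h}$ is even, the uniqueness of $Y_0$ shows that $-Y_0$ is conjugate to $Y_0$ under the Weyl group of $\g s$. Therefore $-\la\in W\la$ and $Y_0\in[\g s,\g s]$.

In general, let $\overline{\g h}$ be the algebraic hull of $\g h$. Then $[\overline{\g h},\overline{\g h}]=[\g h,\g h]$. On each subalgebra lying between $[\g h,\g h]$ and $\overline{\g h}$, the function $\Phi$ is the restriction of $\Phi_{\overline{\g h}}$. All these subalgebras contain the vector $Y_0$ of $\overline{\g h}$, so $\la(\overline{\g h})$ works for all of them.
\end{proof}

The eigenvalues of $Y$ and the vector $Y^+$ depend continuously on $Y$. Hence
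\begin{equation}\label{eqclo}
\text{if $\g h_n\to\g r$ and $\la(\g h_n)=\la$ for all $n$, then $\Phi_{\g r}(Y)\le\sca\la{Y^+}$ on $\g r$.}
\end{equation}

In Sections \ref{secort} to \ref{secorb}, eigenvalues and Killing forms are taken over $\C$. For a complex pair $(\g g,\g h)$, this halves both $\Phi_{\g h}$ and the scalar product. It does not change the vectors $\la(\g h)$ and $\delta_I$.

\subsection{Orthogonal representations}\label{secort}
\bq
The following inequality is the heart of the paper.
\eq

In this section $K$ is any compact connected Lie group, $i\g k$ carries an invariant scalar product, and $\mathcal V$ is a real representation of $K$. For $Y\in i\g k$, we compute $\rho_{\g k}(Y)$ and $\rho_{\mathcal V}(Y)$ on the complexifications. Let $\g k_*$ be a principal isotropy algebra of $\mathcal V$. Let $\delta_*\in i[\g k_*,\g k_*]$ be the half sum of a system of positive roots of $\g k_*$. Its $K$-orbit does not depend on the choices.

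\begin{Prop}\label{proort}
For all $Y\in i\g k$, one has
\[
\Psi(Y):=\rho_{\g k}(Y)-\rho_{\mathcal V}(Y)-2\max_{k\in K}\sca{\Ad k\,\delta_*}Y\;\le\;0 .
\]
\end{Prop}

\begin{proof}
We use induction on $\dim K$. We may remove the fixed vectors of $\mathcal V$. If then $\mathcal V=0$, one has $\g k_*=\g k$ and $\Psi=0$. Assume $\mathcal V\neq0$.

{\bf First case: $iY$ kills a nonzero vector $v$.} The stabilizer $\g k_v$ contains $iY$ and is smaller than $\g k$. Write $\mathcal V\simeq\g k/\g k_v\oplus\mathcal N$ as a $K_v$-module. Then
\[
\rho_{\g k}(Y)-\rho_{\mathcal V}(Y)=\rho_{\g k_v}(Y)-\rho_{\mathcal N}(Y).
\]
By the slice theorem, a principal isotropy algebra of $\mathcal N$ is also one of $\mathcal V$. The induction hypothesis for the identity component of $K_v$ gives $\Psi(Y)\le0$.

{\bf Second case: $iY$ is invertible on $\mathcal V$.} Choose a Cartan subalgebra $\g t\ni iY$ and positive roots for which $Y$ is dominant. Let $\delta_K$ be their half sum, and conjugate $\delta_*$ to a dominant element of $i\g t$. The weights of $\mathcal V_\C$ come in opposite pairs. Let $\eta$ be the sum, with multiplicity, of those which are positive at $Y$. Let $\Gamma\subset i\g t$ be the open convex cone on which all of these are positive. One has $\rho_{\mathcal V}\ge\sca\eta\cdot$ on $i\g t$, with equality on $\overline\Gamma$. Hence
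\begin{equation}\label{eqpsi}
\Psi=\sca{2\delta_K-\eta-2\delta_*}{\cdot}\qquad\text{on the dominant part of }\overline\Gamma .
\end{equation}
Each simple root $\alpha$, with reflection $s_\alpha$, has the following properties.
\begin{itemize}
\item[(a)] The number $\sca\eta{\alpha^\vee}$ is an even integer. Indeed $\eta/2$ is a weight of $\g k_\C$ in the spin module of $\g{so}(\mathcal V_\C)$.
\item[(b)] If $\alpha$ vanishes at a point of $\Gamma$, then $\sca\eta{\alpha^\vee}=0$. Indeed $s_\alpha$ then permutes the weights whose sum is $\eta$.
\item[(c)] One has $\sca\eta{\alpha^\vee}\ge0$. This follows from (b) if $\alpha(Y)=0$, and otherwise from $\sca\eta{s_\alpha Y}\le\rho_{\mathcal V}(s_\alpha Y)=\rho_{\mathcal V}(Y)=\sca\eta Y$.
\end{itemize}
If some simple root $\alpha$ has $\sca\eta{\alpha^\vee}\ne0$, set $Z:=\alpha^\vee$. Then
\[
\sca\eta Z\ge2=\sca{2\delta_K}Z\quad\text{and}\quad\sca{\delta_*}Z\ge0 .
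\]
Otherwise $\eta$ is central and nonzero, and we set $Z:=\eta$. It is orthogonal to $\delta_K$ and to $\delta_*$. In both situations $\sca\eta Z>0$, and the linear form \eqref{eqpsi} is nonpositive at $Z$.

Since $\sca\eta Z>0$, the half-line $Y-tZ$ leaves $\Gamma$ at some time $t_0>0$. It stays dominant until then. This is clear if $Z$ is central. If $Z=\alpha^\vee$, the other simple roots do not decrease along it, and $\alpha$ has no zero on $\Gamma$ by (b). Therefore $\Psi(Y)\le\Psi(Y-t_0Z)$. A weight vanishes at $Y-t_0Z$, so the first case applies to this point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmort}]
We may assume that $\g h$ and $V$ are complex \cite[Lem.~2.12]{BK3}. Then $V$ is the complexification of a real representation $\mathcal V$ of a compact form of $\g h$ \cite[Lem.~2.3]{BK3}. Its principal points are Zariski dense in $V$. So $\g k_*$ is abelian and $\delta_*=0$.
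\end{proof}

\subsection{Rho, Lim and Tra}\label{secrho}
\bq
We apply Proposition \ref{proort} to a cotangent bundle.
\eq

We need the following results of Knop: see \cite[\S8]{Kn1} and \cite[\S\S2--3]{Kn2}, or \cite[\S\S4, 8, 23]{Ti}.

\begin{Fact}\label{facknop}
Let $M$ be a connected complex reductive group and $X$ a smooth irreducible quasi-affine $M$-variety. There is a set $I_X$ of simple roots of $M$ whose opposite standard parabolic subgroup $LU^-$ has these properties.
\begin{itemize}
\item[(1)] There is a locally closed subvariety $\Sigma\subset X$, fixed pointwise by $[L,L]$, such that $U^-\times\Sigma\to X$ is an open immersion.
\item[(2)] The stabilizer of a generic point of $T^*X$ is conjugate to a group lying between $[L,L]$ and $L$. The image of this point under the moment map is semisimple, with centralizer conjugate to $L$.
\item[(3)] The group $LU^-$ is the stabilizer of a line in $\C[X]$.
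\end{itemize}
\end{Fact}

Let $M$ be a standard Levi subgroup of $G$, and $J\subset\Pi$. Property (1) implies
\begin{equation}\label{eqfree}
\text{some point of $X$ has trivial stabilizer in $\g u_J^-\cap\g m$}\iff J\supset I_X .
\end{equation}
Indeed, if $J\supset I_X$, then $\g u_J^-\cap\g m$ lies in the Lie algebra of $U^-$. If $\alpha\in I_X\smallsetminus J$, the root space $\g g_{-\alpha}\subset\g u_J^-\cap\g m$ fixes $\Sigma$. Since $U^-$ normalizes $\g u_J^-\cap\g m$, the stabilizer is then nonzero on $U^-\Sigma$, hence everywhere.

Now let $\g h$ be a complex subalgebra of $\g g$, and $\g h'$ the last term of its derived series. The algebra $\g h'$ is algebraic, and $\la:=\la(\g h)=\la(\g h')$. We apply the notations of Section \ref{secnot} to its connected group $H'=SV$, and define
\[
X:=M\times_SE\qquad\text{and}\qquad I:=I_X .
\]

\begin{Lem}\label{lemkey}
{\rm(i)} One has $|\la|^2\le\sca{\delta_I^+}\la$.\\
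{\rm(ii)} If a conjugate of $\g h$ meets $\g u_J^-$ trivially, then $I\subset J$.
\end{Lem}

\begin{proof}
(i) Consider the real representation $\mathcal V:=\g k_M/\g k_S\oplus E$ of $K_S$. Its complexification is $\g m/\g s\oplus E\oplus E^*$. So $T^*X\simeq M\times_S\mathcal V_\C$, and \eqref{eqphi} reads $2\Phi_{\g h'}=\rho_{\g s}-\rho_{\mathcal V}$. The principal points of $\mathcal V$ are Zariski dense in $\mathcal V_\C$. By Fact \ref{facknop}(2), $[\g k_*,\g k_*]_\C$ is thus conjugate to $[\g l_I,\g l_I]$. Using the Killing form of $\g g$ as scalar product, we get $\delta_*^+=\delta_I^+$. Proposition \ref{proort}, applied to the vector $Y_0\in\g a_S$ of Lemma \ref{lemopt}, gives
\[
|\la|^2=\Phi_{\g h'}(Y_0)\le\max_{k\in K_S}\sca{\Ad k\,\delta_*}{Y_0}\le\sca{\delta_I^+}\la .
\]

(ii) We adapt \cite[Lem.~5.8]{BK4}. The set of $g$ such that $\Ad g\,\g h'\cap\g u_J^-=0$ is Zariski open, nonempty, and stable under left translation by the group $N^-$ opposite to $N$. Since $N^-Q$ is dense in $G$, this set contains an element $g=m\exp(e)v$ with $m\in M$, $e\in E$ and $v\in V$. The stabilizer $\g s_e$ commutes with $\exp(e)$. So $\Ad g\,\g h'$ contains $\Ad m\,\g s_e$, which is the stabilizer in $\g m$ of the point $[m,e]$ of $X$. Now apply \eqref{eqfree}.
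\end{proof}

\begin{Lem}\label{lemlim}
Let $\g r$ be a complex subalgebra normalized by $\g n$. There is $J\subset\Pi$ such that $[\g l_J,\g l_J]\subset\g r\subset\g p_J$ and $\Phi_{\g r}(\delta_J)=|\delta_J|^2$. Moreover $\g p_J$ is the normalizer of $\g r+\g n$.
\end{Lem}

\begin{proof}
Any subalgebra containing $\g n$ lies between $[\g p_J,\g p_J]$ and $\g p_J$ for some $J$, and has normalizer $\g p_J$. This is classical: by Chevalley's theorem, its algebraic hull is the stabilizer of a line spanned by a sum of highest weight vectors. Apply this to $\g r+\g n$, in which $\g r$ is an ideal with nilpotent quotient. It follows that $\g r$ contains $[\g l_J,\g l_J]$, and that this algebra acts trivially on $\g p_J/\g r$. At the point $\delta_J$ we get $\Phi_{\g r}=\frac12\rho_{\g g}-\rho_{\g u_J}=\frac12\rho_{\g l_J}=|\delta_J|^2$.
\end{proof}

For $I\subset J$, the vector $\delta_I$ is the orthogonal projection of $\delta_J$ on the span of $I$. Hence
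\begin{equation}\label{eqnorm}
I\subsetneq J\;\Longrightarrow\;|\delta_I|<|\delta_J| .
\end{equation}

\begin{proof}[Proof of $Rho$, $Lim$ and $Tra$]
Let $\g r$ be a limit of $\g h$ normalized by $\g n$, and let $J$ be given by Lemma \ref{lemlim}. Since $\g r\cap\g u_J^-=0$, the same holds for the conjugates of $\g h$ near $\g r$. So $I\subset J$ by Lemma \ref{lemkey}(ii). By \eqref{eqclo} and Lemma \ref{lemkey}(i),
\[
|\delta_J|^2\le\sca\la{\delta_J^+}\qquad\text{and}\qquad|\la|^2\le\sca{\delta_I^+}\la .
\]
Thus $|\delta_J|\le|\la|\le|\delta_I|$, and $J=I$ by \eqref{eqnorm}. This proves $Lim$. Adding the two inequalities gives $|\la-\delta_I^+|^2\le0$, which is $Rho$. Finally $Tra$ follows from Lemma \ref{lemkey}(ii) and from $\g r\cap\g u_I^-=0$. It shows that $I$ is unique.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corloc}]
Let $\g h_n\to\g h$, with $I(\g h_n)=J$ for all $n$. Transversality is an open condition, so $J\subset I(\g h)$. By \eqref{eqclo} and $Rho$, one has $|\delta_{I(\g h)}|\le|\delta_J|$. Hence $J=I(\g h)$ by \eqref{eqnorm}.
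\end{proof}

\subsection{Orb and Rep}\label{secorb}
\bq
These two conditions now follow from Knop's theory.
\eq

By construction $\g h$ and $\g h'$ have the same type $I$. The group $H'$ has no nontrivial character, so $G/H'$ is quasi-affine. Comparing \eqref{eqfree} with $Tra$ gives
\begin{equation}\label{eqtype}
I_{G/H'}=I .
\end{equation}

\begin{proof}[Proof of $Orb$]
Let $\g z_I$ be the center of $\g l_I$. By Fact \ref{facknop}(2),
\[
\g h^\perp\subset\g h'^\perp\subset\overline{\Ad G\,\g z_I}\subset\Ad G\,(\g z_I+\g u_I),
\]
the last set being closed. So the nilpotent elements of $\overline{\Ad G\,\g h^\perp}$ lie in $\Ad G\,\g u_I$, and all centralizers have dimension at least $\dim\g l_I$. Conversely, for a limit $\g r\subset\g p_I$, the set $\overline{\Ad G\,\g h^\perp}$ contains $\g r^\perp\supset\g u_I$. By Richardson's theorem, $\g u_I$ has an element with centralizer of dimension $\dim\g l_I$. By semicontinuity, so does $\g h^\perp$.
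\end{proof}

\begin{proof}[Proof of $Rep$]
Let $\ell$ be an $\g h$-stable line in the module $V_\mu$ of highest weight $\mu$. The orbit closure of the pair $(\g h,\ell)$ contains an $N$-fixed pair $(\g r,\ell_0)$. The line $\ell_0$ is the highest weight line, so $\g r\subset\g p_{I_\mu}$, and $Lim$ gives $I\subset I_\mu$.

Conversely, the line of Fact \ref{facknop}(3) generates a copy of $V_\mu^*$ in $\C[G/H']$, with $I_\mu=I$. So $\g h'$ kills a nonzero vector of $V_\mu$. The solvable algebra $\g h/\g h'$ stabilizes a line of such vectors.
\end{proof}

\subsection{Quasi-split groups}
\bq
We prove the algebraic part of Theorem \ref{thmqs}.
\eq

Here $\g n_\C$ is the nilradical of a Borel subalgebra of $\g g_\C$, and $\g a^+$ lies in the corresponding Weyl chamber. Let $\g r$ be a real limit of $\g h$ normalized by $\g n$. Then $\g r_\C$ is a limit of $\g h_\C$, and Lemma \ref{lemlim} holds for it with $J=I$. Hence $\g p_I$ is defined over $\R$, and $\delta_I\in\g a\cap\g r$. Now \eqref{eqclo}, and $Rho$ for $\g h_\C$, give
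\[
|\delta_I|^2=\Phi_{\g r}(\delta_I)\le\sca{\la(\g h)}{\delta_I^+}
\quad\text{and}\quad
|\la(\g h)|^2=\Phi_{\g h_\C}(Y_0)\le\sca{\delta_I^+}{\la(\g h)} .
\]
Adding these yields $\la(\g h)=\delta_I^+$.

By $Orb$ and Zariski density, $I$ is empty if and only if $\g h^\perp$ has a regular element. If $I$ is empty, $\g r$ is solvable. If $\g h$ has a solvable limit, so does $\g h_\C$, and $I$ is empty by $Tra$.

In Theorems \ref{thmcom} and \ref{thmqs}, the Lie algebras of $H$ and $P_I$ therefore have the same vector $\la$. So their remaining assertions follow from Theorem \ref{thmreal} and from fact (T1) below.

\section{Decay of matrix coefficients}\label{secdec}

This chapter proves Theorem \ref{thmreal}. With Theorem \ref{thmind} in view, we give the two basic estimates for induced representations.

\subsection{Spherical functions and volumes}
\bq
We collect the classical estimates that we need.
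\eq

For $\mu\in\g a$ and $Y\in\g a^+$, one has \cite[Ch.~VII]{Kna}
\begin{equation}\label{eqsph}
c\,e^{\sca{\mu^+-\delta}Y}\le\ph_\mu(e^Y)\le C(1+|Y|)^d\,e^{\sca{\mu^+-\delta}Y}.
\end{equation}
Also $\ph_\mu(xgy)\le C\ph_\mu(g)$ for $x,y$ in a compact set. The same holds for the spherical functions $\ph^M_\mu$ of a Levi subgroup $M$. From \cite{CHH} we use two facts.
\begin{itemize}
\item[(T1)] A representation of a semisimple group is tempered if it is generated by vectors whose diagonal coefficients lie in $L^{2+\varepsilon}$ for all $\varepsilon>0$.
\item[(T2)] In a tempered representation of a reductive group, the coefficients of smooth vectors are $O(\ph_0)$.
\end{itemize}
Finally, let $B$ be a compact neighborhood of $0$ in a space $E$ on which $\g a_S$ acts diagonalizably. Then \cite[Lem.~2.8]{BK2}
\begin{equation}\label{eqvol}
e^{-\operatorname{tr}_E(Y)/2}\vol(e^YB\cap B)\asymp e^{-\rho_E(Y)}\qquad\text{for }Y\in\g a_S .
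\end{equation}

\subsection{The lower bound}
\bq
We test on vectors supported near the base point, as in \cite{BK2,BK4}. We must exclude cancellations, since $\sigma$ is arbitrary.
\eq

\begin{Lem}\label{lemlow}
Let $H=SV$ be an algebraic subgroup of an algebraic group $G_1$, let $\sigma$ be a unitary representation of $H$, and $\pi:=\Ind_H^{G_1}\sigma$. There are $c>0$ and a linear map $\xi\mapsto f_\xi$, from smooth vectors of $\sigma$ to smooth vectors of $\pi$, such that
\[
|\sca{\pi(e^Y)f_\xi}{f_{\xi'}}|\ge c\,e^{-\rho_{\g g_1/\g h}(Y)}\,|\sca{\sigma(e^Y)\xi}{\xi'}|\qquad\text{for all }Y\in\g a_S .
\]
When $\sigma$ is trivial, $f_1$ is nonnegative, continuous and compactly supported.
\end{Lem}

\begin{proof}
Let $\g c$ be an $\g a_S$-stable complement of $\g h$ in $\g g_1$. We claim that, for a small enough ball $B\subset\g c$,
\begin{equation}\label{eqret}
b,b'\in B\ \text{ and }\ e^Y\exp(b)H=\exp(b')H\quad\Longrightarrow\quad b'=e^{\ad Y}b .
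\end{equation}
By Chevalley's theorem, $G_1/H$ is a finite cover of a locally closed orbit $G_1x_0$ in a projective space. Take an affine chart centered at $x_0$ on which $\g a_S$ acts linearly, with a Euclidean norm making its weight spaces orthogonal. Let $B_1\subset\g c$ be a ball such that $b\mapsto\exp(b)x_0$ is injective on $2B_1$. Let $\Omega$ be a ball of the chart, centered at $x_0$, with $\Omega\cap G_1x_0\subset\exp(B_1)x_0$. Choose $B\subset B_1$ with $\exp(B)x_0\subset\Omega$.

The function $t\mapsto\|e^{tY}x\|^2$ is convex. So, under the assumption of \eqref{eqret}, the path $\exp(e^{t\ad Y}b)x_0$ stays in $\Omega$ for $0\le t\le1$. Therefore $e^{t\ad Y}b$ cannot leave $B_1$, and \eqref{eqret} follows.

Take $\beta\in C_c^\infty(B)$, nonnegative and equal to $1$ near $0$. Let $f_\xi$ be the section supported in $\exp(B)H$ with $f_\xi(\exp b)=\beta(b)\,\xi\,|db|^{1/2}$. By \eqref{eqret},
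\[
\sca{\pi(e^Y)f_\xi}{f_{\xi'}}=\sca{\sigma(e^Y)\xi}{\xi'}\;e^{-\operatorname{tr}_{\g c}(Y)/2}\int_{\g c}\beta(e^{-\ad Y}b)\beta(b)\,db .
\]
We conclude with \eqref{eqvol}.
\end{proof}

\subsection{The upper bound}
\bq
We induce in three steps, along $H\subset SU\subset Q\subset G$.
\eq

Keep the notations of Section \ref{secnot}. Let $\sigma$ be a unitary representation of $H$ with a cyclic vector $\xi$. For $Y\in\g a_S^+$, set
\[
\psi(Y):=\sup\{\,|\sca{\sigma(vs)\xi}\xi| \;:\; v\in V,\ s\in K_Se^YK_S\,\}.
\]

\begin{Prop}\label{proup}
The representation $\pi:=\Ind_H^G\sigma$ has a generating set $\mathcal F$ with the following property. If $\Lambda\subset\g a$ is a finite set such that
\begin{equation}\label{eqhyp}
\psi(Y)\,e^{\Phi_{\g h}(Y)}\le C\max_{\mu\in\Lambda}e^{\sca\mu Y}\qquad\text{for all }Y\in\g a_S^+,
\end{equation}
then each $f\in\mathcal F$ satisfies $|\sca{\pi(g)f}f|=O\big(\sum_{\mu\in\Lambda}\ph_\mu(g)\big)$ on $G$.
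\end{Prop}

\begin{proof}
At each step we build a family of vectors of an induced representation. Its span is stable under multiplication by continuous functions on the base, and its values generate the fiber. By the imprimitivity theorem, it generates the representation. Throughout, $s\in K_Se^YK_S$ with $Y\in\g a_S^+$.

{\bf First step.} Let $F:=SU$ and $\tau_1:=\Ind_H^F\sigma$. Use the section $\exp\colon E\to F$ of $F\to F/H$, and take $f_1:=\beta\otimes\xi$ with $\beta\in C_c(E)$. This section lies in $U$. So the cocycle of an element $us$, with $u\in U$, takes its values in $Vs$. Hence
\[
|\sca{\tau_1(us)f_1}{f_1}|\le\psi(Y)\,\sca{\pi_{F/H}(us)|\beta|}{|\beta|}.
\]
By the domination result \cite[Cor.~4.6]{BK2}, restated in \cite[Prop.~4.5]{BK4}, there is a bounded compactly supported function $\beta_0$ on $E$ such that the last coefficient is at most $\sca{\pi_E(s)\beta_0}{\beta_0}$ for all $u$ and $s$. Here $\pi_E$ is the representation of $S$ in $L^2(E)$. By \eqref{eqvol},
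\begin{equation}\label{eqst1}
|\sca{\tau_1(us)f_1}{f_1}|\le C\,\psi(Y)\,e^{-\rho_E(Y)} .
\end{equation}

{\bf Second step.} Let $\tau_2:=\Ind_F^Q\tau_1$. The base $Q/F=M/S$ has an invariant measure. Let $B\subset\g m$ be a small $K_M$-invariant ball, and let $\gamma\in C_c(M)$ have support $D$ with $D^{-1}D\subset\exp B$. Define
\[
f_2(x):=\int_S\gamma(xs)\,\tau_1(s)f_1\,ds\qquad\text{for }x\in M .
\]
For $u\in U$ and $m\in M$, one computes
\[
\sca{\tau_2(um)f_2}{f_2}=\int_S\int_M\overline{\gamma(x)}\,\gamma(m^{-1}xs)\,\sca{\tau_1(x^{-1}ux\,s)f_1}{f_1}\,dx\,ds .
\]
The inner integral is over $D\cap mDs^{-1}$. If $x_0$ and $x$ belong to this set, then both $y:=x_0^{-1}x$ and $s^{-1}ys$ lie in $\exp B$. The exponential map is injective on $\Ad M\,B$, so $\log y\in B\cap\Ad s\,B$. By \eqref{eqvol},
\[
\vol(D\cap mDs^{-1})\le Ce^{-\rho_{\g m}(Y)} .
\]
Moreover this set is empty unless $m\in DsD^{-1}$. That condition confines $Y$ to a set $R_m$ which is covered by a bounded number of balls of bounded radius. On $R_m$ one has $\ph^M_\mu(e^Y)\le C\ph^M_\mu(m)$.

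In Cartan coordinates, the Haar measure of $S$ has density $O(e^{\rho_{\g s}(Y)})$. By \eqref{eqphi}, one has $\rho_{\g s}-\rho_{\g m}-\rho_E=\Phi_{\g h}-\frac12\rho_{\g m}$. Using \eqref{eqst1}, then \eqref{eqhyp} and the lower bound \eqref{eqsph} for $M$, we obtain
\begin{equation}\label{eqst2}
|\sca{\tau_2(um)f_2}{f_2}|\le C\int_{R_m}\psi(Y)\,e^{\Phi_{\g h}(Y)-\rho_{\g m}(Y)/2}\,dY\le C'\sum_{\mu\in\Lambda}\ph^M_\mu(m).
\end{equation}

{\bf Third step.} We have $\pi=\Ind_Q^G\tau_2$. For $\zeta\in C(K)$, define
\[
f(k):=\int_{K_M}\zeta(kl)\,\tau_2(l)f_2\,dl\qquad\text{for }k\in K .
\]
These vectors form the set $\mathcal F$. Write $gk=k'um$ with $k'\in K$, $u\in U$ and $m\in M$. The bound \eqref{eqst2} is unchanged by left and right translation by $K_M$. Hence
\begin{align*}
|\sca{\pi(g)f}f|&\le\int_K|\det\Ad_{\g u}m|^{-1/2}\,|\sca{\tau_2(um)f(k)}{f(k')}|\,dk\\
&\le C\sum_{\mu\in\Lambda}\int_K|\det\Ad_{\g u}m|^{-1/2}\,\ph^M_\mu(m)\,dk\;=\;C\sum_{\mu\in\Lambda}\ph_\mu(g).
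\end{align*}
The last equality follows from the integral formulas defining $\ph_\mu$ and $\ph_\mu^M$.
\end{proof}

\subsection{The exact formula}
\bq
We now remove the constants from these two bounds.
\eq

\begin{proof}[Proof of Theorem \ref{thmreal}]
Let $H_1$ be the connected subgroup with Lie algebra $[\g h,\g h]$. It is algebraic and normal in $H$, and $H/H_1$ is amenable. So $\pi_{G/H}$ is weakly contained in $\pi_{G/H_1}$. With the Herz majoration principle for the opposite inequality, this gives
\[
\|\pi_{G/H}(\nu)\|=\|\pi_{G/H_1}(\nu)\|
\]
for every finite positive measure $\nu$. Also $\la([\g h,\g h])=\la$. In the first two steps below, which only concern such norms, we may thus assume that $H$ is algebraic. Write $\pi:=\pi_{G/H}$.

{\bf First step: $\Xi_{G/H}\le\ph_\la$.} We use the spectral radius argument of \cite{CHH}. By Lemma \ref{lemopt}, the trivial representation of $H$ satisfies \eqref{eqhyp} with $\Lambda=\{Y_0\}$. So the translates of the vectors of $\mathcal F$ form a total set of vectors $f$ with $|\sca{\pi(g)f}f|\le C_f\ph_\la(g)$. Let $\check\nu$ be the image of $\nu$ under inversion. Computing the moments of the spectral measures of $\pi(\nu)^*\pi(\nu)$ at these vectors gives
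\begin{equation}\label{eqrad}
\|\pi(\nu)\|\le\limsup_{n\to\infty}\Big(\int_G\ph_\la\,d(\check\nu*\nu)^{*n}\Big)^{1/2n}.
\end{equation}
Take for $\nu$ the bi-$K$-invariant probability measure on $KgK$. The left side is $\Xi_{G/H}(g)$. The right side is $(\ph_\la(g)\ph_\la(g^{-1}))^{1/2}$, which equals $\ph_\la(g)$ since $-\la\in W\la$.

{\bf Second step: the heat kernel.} This step is close in spirit to the computation of the bottom of the spectrum in \cite{AZ}. Let $h_t>0$ be the heat kernel of $G/K$, viewed as a bi-$K$-invariant function on $G$. One has $\int h_t\ph_\la=e^{t(|\la|^2-|\delta|^2)}$. By Anker and Ji \cite{AJ}, for $t\ge1$ and $Y\in\g a^+$ with $|Y|=O(t)$,
\[
h_t(e^Y)\ge c\,t^{-d}\,e^{-t|\delta|^2-\sca\delta Y-|Y|^2/4t} .
\]
Note that $\rho_{\g g/\g h}(Y_0)=\sca\delta\la-|\la|^2$. Fix a compact ball $B$ in the interior of $\g a^+$. Let $f_1\ge0$ be the vector of Lemma \ref{lemlow}. Choose a $K$-invariant vector $v$ with $v\ge\pi(x)f_1$ for all $x$ in a large compact set. Since $Y_0$ is conjugate to $\la$, that lemma gives
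\[
\sca{\pi(e^Y)v}v\ge c\,e^{2t(|\la|^2-\sca\delta\la)}\qquad\text{for }t\ge1\text{ and }Y\in2t\la+B .
\]
On $2t\la+B$, the Haar measure of $G$ has density at least $c\,e^{2\sca\delta Y}$ in Cartan coordinates. All coefficients of $v$ are nonnegative, so multiplying the three estimates gives
\[
\sca{\pi(h_t)v}v\ge c\,t^{-d}\,e^{t(|\la|^2-|\delta|^2)} .
\]
As $\pi(h_t)=\pi(h_1)^t$ for integers $t\ge1$, we obtain $\|\pi(h_1)\|\ge\int h_1\ph_\la$.

{\bf Third step: equality.} The operator $\pi(h_1)$ is positive. So there are $K$-invariant unit vectors $v_n$ whose coefficients $m_n(g):=\sca{\pi(g)v_n}{v_n}$ satisfy
\[
\lim\int h_1m_n\ge\int h_1\ph_\la .
\]
But $|m_n|\le\ph_\la$ by the first step, and $h_1>0$. Hence a subsequence of $m_n$ converges to $\ph_\la$ almost everywhere. So $\ph_\la$ is positive definite. Since $\ph_\la(e)=1$, Raikov's theorem shows that the convergence is locally uniform.

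This proves $\Xi_{G/H}=\ph_\la$. It also gives $\int\ph_\la\,d(\check\nu*\nu)^{*n}\le\|\pi(\nu)\|^{2n}$, so that \eqref{eqrad} is an equality.
\end{proof}

This also completes the proofs of Theorems \ref{thmcom} and \ref{thmqs}.

\section{Spectrum and induced representations}\label{secapp}

\subsection{The spherical spectrum}
\bq
The infinitesimal character bounds $|\re\mu|$ from below, and Theorem \ref{thmreal} bounds it from above.
\eq

\begin{proof}[Proof of Corollary \ref{corsph}]
By weak containment, $|\ph_\mu|\le\Xi_{G/H}=\ph_{\delta_I}$. By the asymptotics of spherical functions (\cite[\S3]{NPP}, see also \cite[\S3]{LWW}), $\re\mu$ then lies in the convex hull of $W\delta_I$.

Let $H'$ be the connected subgroup whose Lie algebra is the last term of the derived series of $\g h$. It is algebraic and unimodular, and $H/H'$ is amenable. So our representation is weakly contained in $L^2(G/H')$. Since $G$ is quasi-split, its infinitesimal character is $\mu$.

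For unimodular algebraic $H'$, Harris and Oshima \cite[Thm.~1.5(i)]{HO} show that every infinitesimal character in the support of $L^2(G/H')$ has the form $\delta_{\g l}+z$. Here $\g l$ is the centralizer of a generic element of $\g h'^\perp_\C$, the vector $\delta_{\g l}$ is the half sum of its positive roots, and $z$ lies in its center. By \eqref{eqtype} and Fact \ref{facknop}(2), we may take $\g l=\g l_I$. Taking real parts with respect to the real span of the roots, we get
\[
|\delta_I|^2+|\re z|^2=|\re\mu|^2\le|\delta_I|^2 .
\]
So $\re z=0$, and $\re\mu$ is a vertex of the convex hull of $W\delta_I$. For complex $G$ and $H$, this says that $\mu\in W(\delta_I+i(\g z_I\cap\g a))$. These are the parameters of the spherical constituents of the representations $\Ind_{P_I}^G\chi$ with $\chi$ unitary.
\end{proof}

\subsection{Parabolic induction of tempered representations}
\bq
We reduce Theorem \ref{thmind} to Proposition \ref{proup}, using Mackey theory as in Duflo's work \cite{Du}.
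\eq

\begin{Lem}\label{lemmac}
Let $\pi$ be an irreducible unitary representation of an algebraic group $P$. Then $\pi\simeq\Ind_H^P\sigma$, where $H=SV$ is algebraic and $\sigma$ is irreducible, with a smooth $K_S$-finite vector $\xi\ne0$ such that
\[
|\sca{\sigma(vs)\xi}\xi|\le|\sca{\sigma(s)\xi}\xi|\qquad\text{for all }v\in V,\ s\in S .
\]
\end{Lem}

\begin{proof}
Choose $H$ minimal among the algebraic subgroups from which $\pi$ is induced. Then $\sigma$ is irreducible. Let $V_0$ be the identity component of the kernel of $\sigma|_V$. If $V_0=V$, any nonzero smooth $K_S$-finite vector works. Assume $V_0\ne V$.

Let $Z$ be a connected abelian characteristic subgroup of $V/V_0$. The orbits of $H$ in $\widehat Z$ are locally closed. By Mackey's theorem, $\sigma$ is induced from the stabilizer of a character of $Z$. By the minimality of $H$, the group $Z$ acts by a character fixed by $H$, and so $\dim Z\le1$. It follows \cite[4.6.2]{Di} that $V/V_0$ is a Heisenberg group, possibly reduced to its center. This center acts by a nontrivial character and is centralized by $S$.

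By the Stone--von Neumann theorem, $\sigma=\tau\otimes\omega$. Here $\omega$ is the Schr\"odinger--Weil representation, and $\tau$ is a unitary representation of a double cover of $S$. Take $\xi:=\xi_1\otimes\gamma$, where $\xi_1\neq0$ is smooth and $K_S$-finite, and $\gamma$ is the Gaussian vector attached to a maximal compact subgroup of the symplectic group containing the image of $K_S$.

It remains to check that $|\sca{\omega(vs)\gamma}\gamma|\le|\sca{\omega(s)\gamma}\gamma|$. By the Cartan decomposition of the symplectic group, we may assume that $s$ is diagonal. Then $\gamma_s:=\omega(s)\gamma$ is a positive centered Gaussian function, up to a phase. The inequality follows from $\int\gamma_s(x-y)\gamma(x)\,dx\le\int\gamma_s\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmind}]
Assume that $\pi|_L$ is tempered. The representation $\pi$ is weakly equivalent to the set of irreducible representations that it weakly contains. Restriction and induction preserve weak containment, so we may assume that $\pi$ is irreducible.

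Let $H$, $\sigma$ and $\xi$ be given by Lemma \ref{lemmac}. After a conjugation in $P$, one has $S\subset L$. On $\g a_S$,
\[
\tfrac12\rho_{\g l}-\rho_{\g p/\g h}=\tfrac12\rho_{\g g}-\rho_{\g g/\g h}=\Phi_{\g h} .
\]
Apply Lemma \ref{lemlow} with $G_1=P$ to a basis of the span of $\sigma(K_S)\xi$. With (T2) and \eqref{eqsph} for $L$, and then Lemma \ref{lemmac}, it gives
\[
\psi(Y)\le C(1+|Y|)^d\,e^{-\Phi_{\g h}(Y)}\qquad\text{for }Y\in\g a_S^+ .
\]
So, for every $\varepsilon>0$, condition \eqref{eqhyp} holds with a finite set $\Lambda$ of vectors of norm at most $\varepsilon$. By Proposition \ref{proup} and \eqref{eqsph}, the diagonal coefficients of the vectors of $\mathcal F$ lie in $L^p(G)$ for all $p>2$. By (T1), the representation $\Ind_H^G\sigma=\Ind_P^G\pi$ is tempered.

Conversely, assume that $\Ind_P^G\pi$ is tempered. Apply Lemma \ref{lemlow} with $G_1=G$ and $H=P$. With (T2), it bounds the coefficients of smooth vectors of $\pi$ at $e^Y$, for $Y$ in a Cartan subspace of $\g l$, by $C(1+|Y|)^de^{-\rho_{\g l}(Y)/2}$. Apply this to smooth vectors which are finite under a maximal compact subgroup of $L$. By (T1), $\pi$ is tempered on $[L,L]$, hence on $L$.
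\end{proof}

\subsection{Comments and perspectives}
\bq
We end with the part of the orbit philosophy that we do not prove.
\eq

Corollary \ref{corsph} concerns only the spherical part of the spectrum. The following question is a form, for complex groups, of \cite[Question 2]{HO}.

\begin{question}
Let $G$ and $H$ be complex algebraic, and let $I$ be the type of $\g h$. Is $L^2(G/H)$ weakly contained in $L^2(G/[P_I,P_I])$?
\end{question}

The answer is yes when $I$ is empty, and it is yes for the spherical part in all cases. Our method does not exclude non-spherical representations whose coefficients decay faster than $\ph_{\delta_I}$.

\end{document}
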